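\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}

\title{Murphy's law for augmentations and sheaves on Legendrian knots}
\author{Claude}
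\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the representation theory of every finitely presented ring $R$ occurs in the sheaf category of a Legendrian knot in $\R^3$. Over every field, the sheaves on this knot whose negative self-extensions attain a certain upper bound form the category of finite dimensional $R$-modules. In rank one, the points of any affine scheme of finite type over $\Z$ are the homotopy classes of augmentations with a given Chekanov polynomial. We also determine how Chekanov's invariant can depend on the coefficients: the classes of fields over which it separates a pair of knots are exactly the finite Boolean combinations of Diophantine classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Legendrian knot $\Lambda\subset\R^3$ of rotation number zero carries two kinds of categorical invariants over a field $\K$. The first comes from holomorphic disks. An augmentation $\epsilon$ of the Chekanov--Eliashberg DGA has a linearized homology $LCH^\epsilon_*$, whose Poincar\'e polynomial is called a \emph{Chekanov polynomial}. The set $\cP(\Lambda;\K)$ of these polynomials is the invariant of \cite{Che}, and the augmentations are the objects of an $A_\infty$-category $\mathcal{A}ug_+(\Lambda;\K)$. The second comes from microlocal sheaf theory: for each $n$ there is a category $\cC_n(\Lambda;\K)$ of constructible sheaves on the front plane with microlocal rank $n$ along $\Lambda$ \cite{STZ}. The two are related as follows.

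\begin{theorem}[{\cite[Theorem 1.3 and \S5]{NRSSZ}}]\label{thm:NRSSZ}
There is an $A_\infty$-equivalence $\mathcal{A}ug_+(\Lambda;\K)\simeq\cC_1(\Lambda;\K)$. Isomorphism classes of objects are DGA homotopy classes of augmentations. If $\epsilon$ corresponds to $\cF$, then $LCH^\epsilon_{1-i}\cong\Ext^i(\cF,\cF)$.
\end{theorem}

An, Bae and Su \cite{ABS} extended this equivalence to bordered Legendrian graphs. They deduced that, after normalization, sheaves over $\F_q$ are counted by ruling polynomials, as is the case for knots \cite{HR,NRSS}. In the same spirit, the existence of an augmentation does not depend on the field \cite{Lev}. Such results suggest that the categories are combinatorial objects with no arithmetic of their own.

We ask what these categories can actually contain, and find that they contain every finitely presented ring. Let $\cC(\Lambda;\K)$ be the full subcategory of the derived category whose objects lie in $\cC_n(\Lambda;\K)$ for some $n\ge0$, and put
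\[
\nu(\cF):=\sum_{i<0}\dim\Ext^i(\cF,\cF).
\]

\begin{theorem}[Theorem \ref{thm:main}]\label{intro:main}
Let $R$ be a finitely presented associative unital ring. There are a Legendrian knot $\Lambda\subset\R^3$ and an integer $c$ with the following properties, for every field $\K$.
\begin{enumerate}
\item Every $\cF\in\cC_n(\Lambda;\K)$ satisfies $\nu(\cF)\le cn^2$.
\item The objects attaining this bound form a full subcategory of $\cC(\Lambda;\K)$ which is $\K$-linearly equivalent to the category of finite dimensional $R\otimes\K$-modules. Microlocal rank corresponds to dimension.
\end{enumerate}
\end{theorem}

The subcategory in (2) is defined by ranks and Ext groups, so it is a Legendrian isotopy invariant. For commutative $R$ it determines the completed local rings of $R\otimes\K$ at all maximal ideals, nilpotents included. In this sense Legendrian knots obey Murphy's law \cite{Vak}. In rank one we obtain a statement about augmentations.

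\begin{corollary}[Corollary \ref{cor:rankone}]\label{intro:rankone}
Let $X$ be an affine scheme of finite type over $\Z$. There are a Legendrian knot $\Lambda$ and a Laurent polynomial $P$ such that, for every field $\K$, the homotopy classes of augmentations of $\Lambda$ with Chekanov polynomial $P$ are in bijection with $X(\K)$.
\end{corollary}

So the polynomial count of augmentations breaks into arbitrary pieces once they are sorted by linearized homology.

Our second theorem says exactly how the choice of field affects the power of Chekanov's invariant. Call a class of fields \emph{Diophantine} if it has the form $\{\K\mid X(\K)\ne\varnothing\}$ for some $X$ as above.

\begin{theorem}[Theorem \ref{thm:fields}]\label{intro:fields}
For a class $\mathcal K$ of fields, the following are equivalent.
\begin{enumerate}
\item There are Legendrian knots $\Lambda,\Lambda'$ of rotation number zero such that $\cP(\Lambda;\K)\neq\cP(\Lambda';\K)$ if and only if $\K\in\mathcal K$.
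\item $\mathcal K$ is a finite Boolean combination of Diophantine classes.
\end{enumerate}
The two knots can be chosen smoothly isotopic, with equal Thurston--Bennequin numbers.
\end{theorem}

For instance, each of $\F_2$, $\F_4$, $\mathbb Q$, $\R$ and $\mathbb C$ separates a pair of knots that the other four do not.

The closest earlier work is by Lipshitz and Ng \cite{LN}. They found torsion in integral linearized homology, through knots whose linearized homology jumps along the zero locus of one coordinate of the augmentation variety. Our construction produces many such jumps at once, each testing a prescribed incidence. Which polynomials occur for individual augmentations or pairs of them was studied in \cite{MS,BG}. The description of sheaves on braid closures by flags is due to \cite{STZ}. Encoding equations by incidences is von Staudt's method, which underlies Mn\"ev universality \cite{Mn,LV,BB}; for its matrix form see \cite{KPY}. Moving a grading while keeping the smooth knot type goes back to Chekanov's examples \cite{Che}.

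Two limits should be stated. The $\Z$-grading is essential, and we prove nothing about periodic gradings. For $n>1$, Theorem \ref{intro:main} concerns sheaves. It becomes a statement about representations of the DGA through the correspondence conjectured in \cite{CNS} and addressed in \cite{Liu}, which we do not use.

\subsection*{Organization}
Section \ref{sec:setup} recalls sheaves on fronts. In Section \ref{sec:probes} we add to a $3$-braid closure some unknots, called probes, whose morphisms to a sheaf measure incidences among its flags. In Section \ref{sec:knots} we place the probes in widely separated degrees, so that they add no new sheaves, and join all components into a knot. The main theorems are proved in Section \ref{sec:murphy}, which ends with examples.

\section{Setup}\label{sec:setup}

\subsection{Sheaves on fronts}
We identify $\R^3=J^1\R_x$ with $T^{\infty,-}\R^2_{xz}$. Every Legendrian carries a $\Z$-valued Maslov potential $\mu$, which at a cusp is greater by one on the upper branch. We use the following facts from \cite[\S\S3--5]{STZ}; see also \cite[\S5]{ABS}. The first two also apply in an open vertical strip or half-plane.

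\begin{enumerate}
\item[(S1)] A constructible complex $\cF$ with micro-support at infinity in $\Lambda$ is locally constant on each region of the front. Its stalk along an arc is that of the region below. So each arc gives a map $\cF(Y)\to\cF(Z)$ from the region below to the region above. At a cusp the composite of the two maps is a quasi-isomorphism, and at a crossing the square of four maps has acyclic total complex. For sheaves in degree $0$ on a front whose bounded regions are disks, and which vanish on the unbounded region, such data are equivalent to the sheaf.
\item[(S2)] The cones of these maps, shifted by $[-\mu]$, form a local system on $\Lambda$. A component on which it vanishes is not in the micro-support. If it has rank $n$ and lies in degree $0$, then $\cF$ has \emph{microlocal rank $n$}. Those $\cF$ which in addition are acyclic for $z\ll0$ form $\cC_n(\Lambda)=\cC_n(\Lambda;\K)$.
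\item[(S3)] A Legendrian isotopy induces an equivalence of sheaf categories preserving each $\cC_n$.
\end{enumerate}
We write $P_\cF(t):=\sum_i\dim\Ext^i(\cF,\cF)\,t^{1-i}$. For a knot and $n=1$, this is the Chekanov polynomial by Theorem \ref{thm:NRSSZ}.

An \emph{eye} $T$ is a front made of two graphs $g\le u$ meeting at two cusps. We extend $g$ and $u$ to $\R$ so that they agree beyond the cusps. Let $\K_T$ be the constant sheaf on $\{g(x)<z\le u(x)\}$. Then $\RHom(\K_T,\K_T)=\K$. If the strands have potentials $d$ and $d+1$, the objects of $\cC_n(T)$ are $\K_T\otimes W[d]$ with $\dim W=n$.

\subsection{Duality and splitting}

\begin{lemma}\label{lem:duality}
If $\cF,\cG$ are constructible, have compact support, and have disjoint micro-supports at infinity, then $\Ext^i(\cG,\cF)\cong\Ext^{2-i}(\cF,\cG)^\vee$.
\end{lemma}

\begin{proof}
Let $\mathbb D$ be Verdier duality. By \cite[Proposition 5.4.14]{KS}, we have $R\mathcal{H}om(\cG,\cF)\cong\mathbb D\cG\otimes\cF[-2]$. Also $\mathbb D\cG\otimes\cF\cong\mathbb D R\mathcal{H}om(\cF,\cG)$. Take global sections.
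\end{proof}

Call integers $d_0,\dots,d_m$ \emph{separated} if any two differ by at least $5$.

\begin{lemma}\label{lem:split}
Let $\Lambda=\Lambda_0\sqcup\dots\sqcup\Lambda_m$ be a Legendrian over the line, a half-line or an interval. Suppose $\mu$ takes values in $\{d_j,d_j+1\}$ on $\Lambda_j$, where the $d_j$ are separated. Then every $\cF\in\cC_n(\Lambda)$ is a direct sum of objects $\cF_j\in\cC_n(\Lambda_j)$.
\end{lemma}

\begin{proof}
Crossing a strand changes the stalk by $\K^n[\mu]$. So the cohomology sheaves of $\cF$ lie in the degrees $-d_j-1$ and $-d_j$. For constructible sheaves on a surface $\Ext^i=0$ when $i>4$, since local Ext sheaves and sheaf cohomology both vanish above degree $2$. Hence the truncation triangles between these pairs of degrees split. This gives $\cF=\bigoplus\cF_j$, with $\cF_j$ in degrees $-d_j-1,-d_j$.

The cone of $\cF_j$ across a strand lies in degrees $[-d_j-2,-d_j]$ and is a summand of $\K^n[\mu]$. It therefore vanishes along $\Lambda_i$ for $i\ne j$. Now apply (S2).
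\end{proof}

\section{Probes}\label{sec:probes}

\subsection{Closures of 3-braids}
Let $\beta=\sigma_{a_1}\cdots\sigma_{a_\ell}$ be a positive $3$-braid word whose permutation is a $3$-cycle. Let $B_\beta$ be the front obtained from three nested eyes by inserting $\beta$ into the lower strands, numbered from the bottom. It is a knot. We put $\mu=0$ on the lower strands and $\mu=1$ on the upper strands. For $0\le i\le\ell$, the $i$-th \emph{window} is a vertical strip, just after the first $i$ crossings, in which the front consists of six disjoint strands.

Let $\dim V=3n$. A \emph{point} is a subspace of dimension $n$, and a \emph{line} is one of dimension $2n$. A \emph{flag} is a chain $0=F_0\subset F_1\subset F_2\subset F_3=V$ with $F_1$ a point and $F_2$ a line. Flags $F$ and $K$ are \emph{opposite} if $V=F_a\oplus K_{3-a}$ for all $a$.

\begin{definition}
A \emph{gallery} of type $\beta$ is a sequence of flags $F^0,\dots,F^\ell$ such that, for $a=a_i$, the flags $F^{i-1}$ and $F^i$ differ only in the $a$-th term, and $F^{i-1}_a$ and $F^i_a$ are complementary in $F^i_{a+1}/F^i_{a-1}$. A \emph{configuration} of rank $n$ is a gallery together with a flag $K$ opposite to both $F^0$ and $F^\ell$. A morphism of configurations is a linear map $V\to V'$ sending each of these subspaces into the corresponding one.
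\end{definition}

\begin{lemma}[cf.\ {\cite[\S6]{STZ}}]\label{lem:braid}
The category $\cC(B_\beta)$ is equivalent to the category of configurations. Each object $\cE$ is a sheaf in degree $0$. Its stalk is $F^i_a$ above the $a$-th lower strand in window $i$, and $V/K_a$ above the $a$-th upper strand counted from the inside. If $n=1$, then $P_\cE=t+\ell-2$.
\end{lemma}

\begin{proof}
Every bounded region can be reached from below by crossing lower strands only. So all stalks lie in degree $0$, the maps across lower strands are injective, and those across upper strands are surjective. Let $V$ be the stalk of the innermost region. In (S1), the crossing conditions define a gallery, and the cusp conditions say that $K$ is opposite to $F^0$ and $F^\ell$. A map of sheaves is determined by its effect on $V$. This proves the equivalence.

Let $n=1$. An endomorphism preserves two opposite flags, so it is diagonalizable. Its eigenvalues are its actions on the microlocal stalks, and these are constant along the knot. Hence $\Ext^0(\cE,\cE)=\K$. The DGA of $B_\beta$ has $\ell$ generators of degree $0$ (the crossings) and three of degree $1$ (the right cusps). Theorem \ref{thm:NRSSZ} and the Euler characteristic now give $P_\cE$.
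\end{proof}

\subsection{Morphisms from an eye}
Let $\Lambda$ be a link and $T$ an eye with strands $g\le u$. We say that $T$ \emph{probes} $\Lambda$ if the front of $\Lambda$ lies below $u$, and the graph of $g$ is transverse to this front and passes above all its cusps and crossings.

Follow the graph of $g$ from left to right. A region that it enters downward and leaves upward is a \emph{valley}. A region that it enters upward and leaves downward is a \emph{peak}. These alternate as $Y_1,Z_1,Y_2,\dots,Z_{r-1},Y_r$.

\begin{lemma}\label{lem:probe}
Suppose $T$ probes $\Lambda$, and $\cE\in\cC_n(\Lambda)$ is a sheaf in degree $0$. Then $\RHom(\K_T,\cE)$ is the complex
\[
\bigoplus_{s=1}^r\cE(Y_s)\longrightarrow\bigoplus_{s=1}^{r-1}\cE(Z_s)
\]
in degrees $0$ and $1$. The component in $\cE(Z_s)$ is the difference of the upward maps from $\cE(Y_s)$ and $\cE(Y_{s+1})$.
\end{lemma}

\begin{proof}
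Put $U=\{z>g(x)\}$ and $U'=\{z>u(x)\}$. There is an exact sequence $0\to\K_{U'}\to\K_U\to\K_T\to0$, and $\cE$ vanishes on $U'$. So we must compute $R\Gamma(U,\cE)$. Cover $U$ by its intersections $U_1,\dots,U_r$ with vertical strips, one for each valley, overlapping only in thin strips at the peaks.

The part of the front in $U_s$ consists of disjoint graphs. All of them pass over the valley $Y_s$, so they are ordered by height. Let $O_1\supset O_2\supset\cdots$ be the open subsets of $U_s$ on their upper sides. Both $U_s$ and $U_s\setminus O_b$ are contractible, so $R\Gamma(U_s,\K_{O_b})=0$. Hence the constant sheaves on the sets $O_b\setminus O_{b+1}$ have no cohomology on $U_s$.

By (S1), $\cE$ is constant on each of these sets, and it is constant with stalk $\cE(Y_s)$ on $U_s\setminus O_1$. Thus $R\Gamma(U_s,\cE)=\cE(Y_s)$. The same argument gives $R\Gamma(U_s\cap U_{s+1},\cE)=\cE(Z_s)$, with the upward maps as restrictions. The lemma follows from Mayer--Vietoris.
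\end{proof}

For $\Lambda=B_\beta$ we can prescribe the itinerary of $g$. The valleys may be any regions with stalks $F^i_a$, $a\le2$, visited in the order of their windows, and a window may be used several times. The peaks may be any regions with stalks $V/K_a$, $0\le a\le3$. Between valleys, $g$ stays above the lower strands. Put
\[
h_T(\cE):=\dim\Hom(\K_T,\cE).
\]
We will use three kinds of probes.
\begin{enumerate}
\item[(I)] The valleys have stalks $S_1,\dots,S_r\subset V$ and all peaks have stalk $V$. Then $h_T=\dim(S_1\cap\dots\cap S_r)$.
\item[(II)] The valleys have stalks $S$ and $0$, and the peak has stalk $V/K_a$. Then $h_T=\dim(S\cap K_a)$.
\item[(III)] Two itineraries of kind (I), one to the left of the other, are joined by a peak with stalk $V/K_3=0$. Then $h_T$ is the sum of their two values.
\end{enumerate}
In each case
\begin{equation}\label{eq:chi}
\dim\Ext^1(\K_T,\cE)=h_T(\cE)-n\chi_T,
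\end{equation}
where the integer $\chi_T$ depends only on the itinerary.

\begin{definition}
A \emph{probed braid} is a link $B_\beta\cup T_1\cup\dots\cup T_m$ in which each $T_j$ probes $B_\beta$ and also probes $T_i$ for all $i<j$.
\end{definition}

Any list of itineraries is realized by a probed braid. Indeed, away from the braid we draw $T_j$ as a thin horizontal band above $B_\beta,T_1,\dots,T_{j-1}$, and over the braid we let its lower strand descend as prescribed. We extend the outermost right cusp of $B_\beta$ and the right cusps of $T_1,\dots,T_m$ horizontally to the far right. There they are stacked in this order from bottom to top.

For $i<j$, Lemma \ref{lem:probe} computes $\RHom(\K_{T_j},\K_{T_i})$. The stalks involved are $0$ or $\K$, so the complex is a sum of cochain complexes of open, closed or half-open intervals. Its cohomology lies in degrees $0$ and $1$, and the dimensions do not depend on $\K$.

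\section{From links to knots}\label{sec:knots}

\subsection{Gluing along fingers}
A \emph{finger} of degree $d$ is a pair of adjacent parallel strands, with potential $d$ below and $d+1$ above. Suppose that the front of a link $L$ ends on the right in stacked fingers of separated degrees $d_0,\dots,d_m$, each closed by a cusp. Suppose that the front of $L'$ begins on the left with the same fingers. Deleting these cusps and joining the fingers gives a link $L\natural L'$.

\begin{lemma}\label{lem:glue}
For an object $\cF$ of $\cC_n(L)$ or $\cC_n(L')$, the stalk inside the $j$-th finger is $W_j(\cF)[d_j]$ for an $n$-dimensional vector space $W_j(\cF)$. The objects of $\cC_n(L\natural L')$ are those obtained by gluing some $\cF\in\cC_n(L)$ to some $\cF'\in\cC_n(L')$ along isomorphisms $W_j(\cF)\cong W_j(\cF')$. The morphism complex between two glued objects, of any ranks, is the fiber of
\[
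\RHom(\cF,\cG)\oplus\RHom(\cF',\cG')\longrightarrow\bigoplus_{j=0}^m\Hom(W_j(\cF),W_j(\cG)).
\]
\end{lemma}

\begin{proof}
All our objects are acyclic for $|z|\gg0$. Consider such objects in a vertical strip meeting only the fingers. By Lemma \ref{lem:split}, each is a sum over $j$ of constant sheaves with stalk $W_j[d_j]$ on the half-closed bands bounded by the fingers. The bands have disjoint closures, so the morphism complexes are $\bigoplus_j\Hom(W_j,W_j')$, in degree $0$.

The same description holds in a half-plane in which the fingers are closed by cusps. So restriction from that half-plane to the strip is an equivalence. Complexes of sheaves glue along open covers, and the conditions defining $\cC_n$ are local. Hence removing the closing cusps does not change the categories of $L$ and $L'$. Gluing the two remaining half-planes along the strip gives the lemma.
\end{proof}

For two knots and a single finger, $L\natural L'$ is the connected sum; the potential of $L'$ can be shifted to match. Scalars show that the map in Lemma \ref{lem:glue} is onto on endomorphisms in rank one. We recover, over every field, the formula of \cite{Che,MS}:
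\begin{equation}\label{eq:sum}
\cP(L\#L';\K)=\{P+P'-t\mid P\in\cP(L;\K),\ P'\in\cP(L';\K)\}.
\end{equation}

\subsection{The comb}
Call $\mathbf d=(d_1,\dots,d_m)$ \emph{admissible} if $0=d_0<d_1<\dots<d_m$ are separated and $d_j\equiv j\pmod4$. An example is $d_j=5j$. Fix an even integer $M\ge d_m/2$.

Apply the first Reidemeister move $m$ times to a standard eye, each time on the top strand. The result is a vertical stack of $m+1$ eyes, whose $j$-th left cusp has potentials $j$ and $j+1$. Push each left cusp to the left, in its own horizontal lane, along a Legendrian arc with $M$ zigzags. This is a Legendrian isotopy, because each turn around a cusp of the arc is a first Reidemeister move. A zigzag changes the degree of the finger by $2$ or $-2$, according to its sign. So we can choose the signs to make the $j$-th finger end in degree $d_j$. We call the resulting standard Legendrian unknot the \emph{comb} $U_{\mathbf d}$.

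\begin{definition}
Let $L$ be a probed braid with $m$ probes, and give $T_j$ the potentials $d_j$ and $d_j+1$. The \emph{probed knot} is $\Lambda(L,\mathbf d):=L\natural U_{\mathbf d}$.
\end{definition}

Each component of $L$ is joined to the comb once, so this is a knot. It has a $\Z$-valued potential, so its rotation number is zero.

\begin{remark}\label{rem:smooth}
For fixed $L$ and $M$, changing $\mathbf d$ changes only the signs of zigzags. A finger is the boundary of the band between a Legendrian arc and its vertical translate, and the two stabilizations of an arc are smoothly isotopic as framed arcs. So the smooth knot type does not change. The numbers of cusps and crossings and the parities of the potentials are preserved, hence so is the Thurston--Bennequin number. The same holds for connected sums of probed knots formed at their extreme cusps.
\end{remark}

\subsection{Sheaves on a probed knot}
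Put $\rho_d(t):=t^d+t^{d-1}+t^{1-d}+t^{-d}$, and write $h_j:=h_{T_j}$.

\begin{proposition}\label{prop:knot}
The category $\cC(\Lambda(L,\mathbf d))$ is equivalent to $\cC(B_\beta)$, by an equivalence preserving microlocal rank. If $\cF$ corresponds to $\cE$ and has rank $n$, then
\begin{equation}\label{eq:P}
P_\cF=P_\cE+n^2Q+n\sum_{j=1}^mh_j(\cE)\,\rho_{d_j}.
\end{equation}
The Laurent polynomial $Q$ depends only on $\mathbf d$, the numbers $\chi_{T_j}$, and the mutual position of the probes. In particular it is independent of $\K$, $n$ and $\cE$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:split}, the objects of $\cC_n(L)$ are the sums
\[
\cE\oplus\bigoplus_{j=1}^m\K_{T_j}\otimes W_j[d_j],\qquad \cE\in\cC_n(B_\beta),\quad\dim W_j=n.
\]
By Lemma \ref{lem:probe} and \eqref{eq:chi}, the morphisms from the $j$-th summand to $\cE$ have dimension $nh_j$ in degree $d_j$, and $nh_j-n^2\chi_{T_j}$ in degree $d_j+1$. By Lemma \ref{lem:duality}, those in the other direction have the same dimensions in degrees $2-d_j$ and $1-d_j$. The morphisms between two different probes have dimensions $n^2$ times fixed numbers. As the $d_j$ are separated, there are no morphisms of degree $0$ between summands on different components.

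By (S3), the objects of $\cC_n(U_{\mathbf d})$ are $\cG_0\otimes W$, where $\cG_0$ is a fixed object of rank one with $\RHom(\cG_0,\cG_0)=\K$. Use the gluing isomorphisms to identify $W$ and all $W_j$ with $W_0(\cE)$. For two glued objects, the map of Lemma \ref{lem:glue} in degree $0$ is
\begin{align*}
\Hom(\cE,\cE')\oplus\Hom(W,W')^{m+1}&\longrightarrow\Hom(W,W')^{m+1},\\
(f,f_1,\dots,f_m,\phi)&\longmapsto(W_0(f)-\phi,\ f_1-\phi,\ \dots,\ f_m-\phi).
\end{align*}
It is onto, and its kernel maps isomorphically to $\Hom(\cE,\cE')$. Every $\cE$ occurs, so passing to $\cE$ is an equivalence. In nonzero degrees the Ext groups are those computed on $L$. Adding up the contributions gives \eqref{eq:P}.
\end{proof}

\section{Murphy's law for Legendrian knots}\label{sec:murphy}

\subsection{Coordinates on a gallery}\label{sec:coordinates}
An \emph{incidence} is a condition $p\subset S$, where $p$ is a point of the gallery and $S$ is a point or line of the gallery or of $K$. By (I) and (II), each incidence has a probe with $h_T=\dim(p\cap S)$. Thus $h_T\le n$, with equality exactly when the incidence holds.

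Write $\Delta^2=(\sigma_2\sigma_1)^3$ for the full twist, and take
\[
\beta=\sigma_1^3\,\sigma_2^3\,(\Delta^2)^N.
\]
Its permutation is a $3$-cycle. We call the $N$ copies of $\Delta^2$ \emph{blocks}. Name the first subspaces of a gallery as follows:
\[
F^0=(p_\infty\subset l_\infty),\qquad q_0=F^1_1,\quad q_1=F^2_1,\qquad v_0=F^4_2,\quad v_1=F^5_2.
\]
For $F=F^3$, for $F=F^6$, and for the last flag $F$ of each block, impose the incidences $F_1\subset p_\infty$ and $q_0\subset F_2$. Since $l_\infty=p_\infty\oplus q_0$, they say that $F=F^0$. Each block $G$ then has the form
\[
(p_\infty,l_\infty),\ (p_\infty,v),\ (p,v),\ (p,l),\ (q,l),\ (q,l_\infty),\ (p_\infty,l_\infty).
\]
We write $v(G),p(G),l(G),q(G)$ for these subspaces.

On the first block $O$, impose $p(O)\subset v_0$ and $q(O)\subset q_0$. Then $V=q_0\oplus p_\infty\oplus W$ with $W:=p(O)$. The point $q_1$ is complementary in $l_\infty$ to both $q_0$ and $p_\infty$, so it identifies them. Similarly $v_1/p_\infty$ is complementary to both $l_\infty/p_\infty$ and $v_0/p_\infty$, so it identifies $q_0$ with $W$. We obtain canonical coordinates $(\xi,\eta,\zeta)$ on $V=W^3$, in which
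\begin{gather*}
l_\infty=\{\zeta=0\},\qquad v_0=\{\xi=0\},\qquad v_1=\{\xi=\zeta\},\qquad p(O)=\{\xi=\eta=0\},\\
p_\infty=\{\xi=\zeta=0\},\qquad q_0=\{\eta=\zeta=0\},\qquad q_1=\{\xi=\eta,\ \zeta=0\}.
\end{gather*}
The gallery conditions say that the possible blocks correspond bijectively to triples $(x,y,s)\in\End(W)^3$, by
\begin{align*}
v&=\{\xi=x\zeta\},& p&=\{\xi=x\zeta,\ \eta=y\zeta\},\\
l&=\{\eta-y\zeta=s(\xi-x\zeta)\},& q&=\{\eta=s\xi,\ \zeta=0\}.
\end{align*}
For $n=1$ a block is a point $(x,y)$ of the affine plane, with a line of slope $s$ through it. We have $O=(0,0,0)$. For blocks $G=(x,y,s)$ and $G'=(x',y',s')$, each of the following equations is a single incidence.
\begin{enumerate}
\item[(a)] $x=0$, $x=1$ or $x=x'$, given by $p(G)\subset v_0$, $v_1$ or $v(G')$.
\item[(b)] $s=0$, $s=1$ or $s=s'$, given by $q(G)\subset q_0$, $q_1$ or $q(G')$.
\item[(c)] $y'=y+s(x'-x)$, given by $p(G')\subset l(G)$. We then say that $G'$ \emph{lies on} $G$.
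\end{enumerate}

\begin{lemma}\label{lem:staudt}
For every finitely presented ring $R$, there are $N$ and a finite list of incidences such that, over every field $\K$, the configurations satisfying them form a category equivalent to that of finite dimensional $R\otimes\K$-modules. Rank corresponds to dimension.
\end{lemma}

\begin{proof}
Introduce generators for $0$, $1$, $-1$ and for all intermediate results in the relations of $R$. We get a finite presentation in which two generators are declared equal to $0$ and $1$, and all other relations have the form $z=a+wu$ with $z,a,w,u$ generators. The generator for $-1$ is fixed by the relation $0=1+w\cdot1$.

Besides $O$, take three blocks $A_u,B_u,C_u$ for each generator $u$, and two blocks $D,D'$ for each relation $z=a+wu$. Impose the following incidences.
\begin{itemize}
\item $A_u$ has $x=0$ and lies on $O$. So $A_u=(0,0,u)$, where we now write $u$ for its slope, an arbitrary element of $\End(W)$. For the generators $0$ and $1$, also require $s=0$ and $s=1$.
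\item $B_u$ has $x=1$ and $s=0$, and lies on $A_u$. So $B_u=(1,u,0)$.
\item $C_u$ has $s=0$, and lies on $B_u$ and on $A_1$. So $C_u=(u,u,0)$.
\item $D$ has $x=0$, has the same slope as $A_w$, and lies on $B_a$. So $D=(0,a,w)$.
\item $D'$ has $s=0$, has the same $x$ as $C_u$, and lies on $B_z$. So $D'=(u,z,0)$.
\item $D'$ lies on $D$. This says $z=a+wu$.
\end{itemize}
Finally impose $p(O)\subset K_1$ and $q_0\subset K_2$. They force $K=(p(O)\subset l(O))$, which is indeed opposite to $F^0=F^\ell$.

Thus a configuration satisfying all incidences is the same as a vector space $W$ with an $R$-module structure. A morphism preserves $q_0,p_\infty,p(O),q_1$ and $v_1$, so it has the form $\phi\oplus\phi\oplus\phi$ for some $\phi\colon W\to W'$. It preserves the remaining subspaces exactly when $\phi$ intertwines the generators.
\end{proof}

\subsection{Universality}

\begin{theorem}\label{thm:main}
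For every finitely presented ring $R$, there are a Legendrian knot $\Lambda$ and an integer $c$ such that, over every field $\K$, we have $\nu(\cF)\le cn^2$ on $\cC_n(\Lambda;\K)$. The objects attaining equality form a category equivalent to that of finite dimensional $R\otimes\K$-modules, with $n$ corresponding to the dimension.
\end{theorem}

\begin{proof}
Take the $m$ incidences of Lemma \ref{lem:staudt}. Let $L$ be a probed braid with one probe for each of them, and put $\Lambda=\Lambda(L,\mathbf d)$ with $d_j=5j$.

The number $\nu(\cF)$ is the sum of the coefficients of $t^i$, $i\ge2$, in \eqref{eq:P}. The term $P_\cE$ contributes nothing, since $\cE$ is a sheaf in degree $0$. So there is an integer $c_0$, depending only on $Q$, such that
\[
\nu(\cF)=c_0n^2+2n\sum_{j=1}^mh_j(\cE).
\]
Put $c=c_0+2m$. Since $h_j\le n$, we have $\nu(\cF)\le cn^2$, with equality exactly when all incidences hold. The theorem follows from Proposition \ref{prop:knot} and Lemmas \ref{lem:braid} and \ref{lem:staudt}.
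\end{proof}

\begin{corollary}\label{cor:rankone}
Let $X=\Spec R$ be of finite type over $\Z$, and let $\Lambda$ be the knot above. There is a Laurent polynomial $P$ such that, over every field $\K$, the homotopy classes of augmentations of $\Lambda$ with Chekanov polynomial $P$ are in bijection with $X(\K)$.
\end{corollary}

\begin{proof}
A finitely generated commutative ring is finitely presented as an associative ring. Put $P=t+\ell-2+Q+\sum_j\rho_{d_j}$. The $\rho_{d_j}$ are linearly independent. By \eqref{eq:P} and Lemma \ref{lem:braid}, an object of rank one has polynomial $P$ exactly when all $h_j=1$. Up to isomorphism these objects are the one-dimensional $R\otimes\K$-modules, that is, the points of $X(\K)$. Now apply Theorem \ref{thm:NRSSZ}.
\end{proof}

\subsection{Dependence on the field}
In this subsection $n=1$. To compare the whole sets $\cP(\Lambda;\K)$, we must control every value of the vector $h=(h_j)$, and not only the largest one.

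\begin{lemma}\label{lem:free}
Any two flags in $\K^3$ have a common opposite flag. Consequently they are the ends of a gallery of type $\Delta^2$, and every gallery extends to a configuration.
\end{lemma}

\begin{proof}
A projective plane is not the union of two lines, so we can choose a point on neither of the given lines. At least three lines pass through it, and one of them avoids both given points. This is a common opposite flag. Opposite flags are joined by a gallery of type $\sigma_2\sigma_1\sigma_2$, and also by one of type $\sigma_1\sigma_2\sigma_1$.
\end{proof}

Put $\square:=\{0,1,2\}^m\times\{0,1\}^2$, and let $\top=(2,\dots,2,1,1)$ be its largest element.

\begin{lemma}\label{lem:gadget}
Let $X$ be an affine scheme of finite type over $\Z$. For all large $m$ there are probed braids $L^+(X)$ and $L^\circ(X)$, each with $m+2$ probes, having the following properties.
\begin{enumerate}
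\item For each admissible $\mathbf d$, they give the same polynomial $Q$ in \eqref{eq:P}.
\item For $L^\circ(X)$, the set of values of $h$ is $\square$ over every field.
\item For $L^+(X)$, this set is $\square$ if $X(\K)\ne\varnothing$, and $\square\setminus\{\top\}$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $X=\Spec\Z[x_1,\dots,x_k]/(f_1,\dots,f_r)$, and put
\[
R=\Z[x_1,\dots,x_k,e]/(ef_1,\dots,ef_r).
\]
Let $\beta$ be the braid of Lemma \ref{lem:staudt} for $R$, and let $p_j\subset S_j$, $1\le j\le m$, be the incidences there which do not involve $K$. We may increase $m$ by repeating one of them. Over every field these incidences can be satisfied, with $e=0$. They can be satisfied together with $q(A_e)=q_1$, which says $e=1$, exactly when $X(\K)\neq\varnothing$.

Append further full twists to $\beta$. By Lemma \ref{lem:free}, the flags at their ends can be chosen arbitrarily. Name the points of these flags, from left to right,
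\[
w_1,\dots,w_m,\qquad r_1,\dots,r_{m+1},\qquad w'_0,\dots,w'_{m+1}.
\]
Put $r_0:=q(A_e)$ and $r_{m+2}:=q_1$. Using probes of kind (III) for $1\le j\le m$, and of kind (I) for the last two, we obtain a probed braid $L^+(X)$ with
\begin{align*}
h_j&=\dim(w_j\cap p_j\cap S_j)+\dim(w'_j\cap r_j\cap r_{j+1})\qquad(1\le j\le m),\\
h_{m+1}&=\dim(w'_0\cap r_0\cap r_1),\\
h_{m+2}&=\dim(w'_{m+1}\cap r_{m+1}\cap r_{m+2}).
\end{align*}
Each of the points $w_j$ and $w'_j$ occurs in just one summand. By moving it we can make that summand $0$, and we can make it $1$ exactly when $p_j\subset S_j$, respectively $r_j=r_{j+1}$. Hence $\top$ is attained exactly when all incidences hold and $r_0=r_1=\dots=r_{m+2}$. This is possible if and only if $X(\K)\ne\varnothing$. The set of values is also closed under decreasing any coordinate.

Let $h\in\square$ be different from $\top$. Choose a coordinate that is not maximal, and let $r_j=r_{j+1}$ be the equality it tests. Take a solution of the incidences with $e=0$. Set $r_i=r_0$ for $i\le j$, and $r_i=r_{m+2}$ for $i>j$. All conditions except this one equality now hold, so a suitable choice of the points $w_i,w'_i$ gives the value $h$. This proves (3).

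To form $L^\circ(X)$, insert a full twist immediately after each crossing of $\beta$, beneath the probes. The probes, their mutual position and the numbers $\chi_{T_j}$ are unchanged, which gives (1). By Lemma \ref{lem:free}, the flags in the windows they visit are now arbitrary. Taking them all equal gives the value $\top$, and (2) follows.
\end{proof}

\begin{proposition}\label{prop:pair}
For affine schemes $X,Y$ of finite type over $\Z$, there are smoothly isotopic Legendrian knots $\Lambda,\Lambda'$ with equal classical invariants such that $\cP(\Lambda;\K)=\cP(\Lambda';\K)$ if and only if $X(\K)$ and $Y(\K)$ are both empty or both nonempty.
\end{proposition}

\begin{proof}
Use the same $m$ for $X$ and $Y$. Choose admissible $\mathbf d,\mathbf d'$ whose $2m+4$ entries are separated, and use the same $M$ for both. Abbreviate $\Lambda(L^*(X),\mathbf d)$ to $X^*_{\mathbf d}$, for $*\in\{+,\circ\}$, and likewise for $Y$. Put
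\[
\Lambda=X^+_{\mathbf d}\,\#\,Y^\circ_{\mathbf d}\,\#\,X^\circ_{\mathbf d'}\,\#\,Y^+_{\mathbf d'},\qquad
\Lambda'=X^+_{\mathbf d'}\,\#\,Y^\circ_{\mathbf d'}\,\#\,X^\circ_{\mathbf d}\,\#\,Y^+_{\mathbf d}.
\]
By Remark \ref{rem:smooth}, these have the same smooth type and classical invariants.

Let $H_X,H_Y\subset\square$ be the sets in Lemma \ref{lem:gadget}(3). By \eqref{eq:sum} and \eqref{eq:P}, the Chekanov polynomials of either knot have the form
\[
Q_0+\sum_ja_j\rho_{d_j}+\sum_ja'_j\rho_{d'_j}.
\]
The polynomial $Q_0$ is the same for both. Indeed, the same four braids occur in each, and by Lemma \ref{lem:gadget}(1) so do the same four polynomials $Q$. For $\Lambda$, the pair $(a,a')$ ranges over $(H_X+\square)\times(H_Y+\square)$. For $\Lambda'$, it ranges over $(H_Y+\square)\times(H_X+\square)$.

All the polynomials $\rho_{d_j},\rho_{d'_j}$ are linearly independent. So the two sets agree exactly when $H_X+\square=H_Y+\square$. Now $2\top\in H+\square$ if and only if $\top\in H$. Hence this happens exactly when $H_X=H_Y$.
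\end{proof}

\begin{theorem}\label{thm:fields}
The classes $\{\K\mid\cP(\Lambda;\K)\ne\cP(\Lambda';\K)\}$, for Legendrian knots $\Lambda,\Lambda'$ of rotation number zero, are exactly the finite Boolean combinations of Diophantine classes. Each is realized by smoothly isotopic knots with equal classical invariants.
\end{theorem}

\begin{proof}
Diophantine classes are closed under finite unions and intersections, by taking disjoint unions and products of schemes.

The augmentations of a knot are the points of an affine scheme of finite type over $\Z$, and the linearized differential is a finite matrix of functions on this scheme. Only finitely many polynomials $P$ can occur. Prescribing $P$ imposes rank conditions, which define a finite union of affine locally closed subschemes. So each class $\{\K\mid P\in\cP(\Lambda;\K)\}$ is Diophantine. This proves one inclusion.

Conversely, let $\mathcal K$ be a finite Boolean combination of Diophantine classes, and write its complement in conjunctive normal form. By the closure properties above, each clause reads
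\[
X_i(\K)\ne\varnothing\ \Longrightarrow\ Z_i(\K)\neq\varnothing,
\]
where $\Spec\Z$ and the empty scheme are allowed. With $Y_i=X_i\times Z_i$, the clause says that $X_i(\K)$ and $Y_i(\K)$ are both empty or both nonempty.

Let $(\Lambda_i,\Lambda'_i)$ be the pair given by Proposition \ref{prop:pair} for $(X_i,Y_i)$. Choose the degrees so that all those used, for all $i$, are separated. Let $\Lambda$ and $\Lambda'$ be the connected sums of the $\Lambda_i$ and of the $\Lambda'_i$. By \eqref{eq:sum} and the linear independence of the $\rho_d$, each of $\cP(\Lambda;\K)$ and $\cP(\Lambda';\K)$ is a product over $i$ of nonempty sets. They agree exactly when all factors agree, that is, when $\K\notin\mathcal K$. Remark \ref{rem:smooth} gives the last assertion.
\end{proof}

\subsection{Examples}

\begin{example}
Let $R=\Z[x,y]/(y^2-x^3+x)$. For the knot of Corollary \ref{cor:rankone}, the augmentation classes over $\F_q$ with polynomial $P$ are counted by the affine points of this elliptic curve. For $R=\Z[x]/(x^N)$ there is one such class over every field, whatever $N\geq1$ is. The objects of higher rank in Theorem \ref{thm:main} recover $N$.
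\end{example}

\begin{example}
Let $R=\Z\langle x,y\rangle/(xy-yx-1)$. In Theorem \ref{thm:main}, the bound $cn^2$ is attained in rank $n>0$ exactly when $\K$ has characteristic $p>0$ and $p$ divides $n$. Necessity follows by taking traces. For sufficiency, use sums of copies of the module $\K[y]/(y^p)$, with $x$ acting as $d/dy$.
\end{example}

\begin{example}
Theorem \ref{thm:fields} gives a pair of knots separated exactly by the fields containing $\F_4$. It gives another pair separated exactly by the fields of characteristic $2$ which do not contain $\F_4$. So enlarging the field can both add and remove distinguishing power. For each prime $p$ there is also a pair separated in characteristic $p$ and in no other. Hence no finite list of fields separates all the pairs that some field separates.
\end{example}

\begin{remark}
All the constructions are effective. By Corollary \ref{cor:rankone} and the first half of the proof of Theorem \ref{thm:fields}, deciding whether a given polynomial lies in $\cP(\Lambda;\mathbb Q)$ is equivalent to Hilbert's tenth problem over $\mathbb Q$. The recent preprints \cite{OAI,BhBu} show that problem to be undecidable. Nothing else in this article depends on them.
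\end{remark}

\end{document}
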